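\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\OO}{\mathcal O}
\newcommand{\la}{\lambda}
\newcommand{\ii}{\mathbf i}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dlog}{\,d\log}

\begin{document}

\title[Monodromy of the Casimir connection]{Monodromy of the Casimir connection for contragredient Lie superalgebras}
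\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the monodromy of the Casimir connection on category $\OO$ for every symmetrizable contragredient Lie superalgebra. The monodromy around any root hyperplane, including those of odd isotropic and of imaginary roots, is expressed through the corresponding slope factor of the quasi-$R$-matrix of the quantum supergroup. For basic Lie superalgebras we also identify the transport across a wall with a quantum even or odd reflection.
\end{abstract}

\maketitle

\section{Introduction}

De Concini and Toledano Laredo conjectured that the monodromy of the Casimir connection \cite{FMTV, MT} of a semisimple Lie algebra is given by Lusztig's quantum Weyl group. Toledano Laredo proved this in \cite{T2}. Appel and Toledano Laredo extended the theorem to symmetrizable Kac--Moody algebras \cite{AT1} and then, for pure braid groups, to all of category $\OO$ \cite{AT2}. These results concern the complexified Tits cone, whose walls are the mirrors of the Weyl group. The connection itself needs no Weyl group. It is defined for an arbitrary symmetric complex matrix \cite{FMTV} and an arbitrary choice of parities, and on each weight space it is regular outside finitely many root hyperplanes. As far as we know, its monodromy has not been determined in this generality, nor even for $\mathfrak{osp}(m|2n)$ or around the imaginary roots of an indefinite Kac--Moody algebra. The Coxeter structures used in \cite{T2, AT1} are not available there, since neither an odd isotropic root nor an imaginary root defines a reflection in the Weyl group.

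In this paper we solve the problem for all symmetrizable contragredient Lie superalgebras and all walls. A generic line through a dominant base point orders the rays of the positive root cone, and the quasi-$R$-matrix $\Theta$ of the quantum supergroup is uniquely an ordered product of factors $\Theta_\alpha$, one for each ray. An analogue of Drinfeld's element \cite{Dr} attaches an operator $u_\alpha$ to each factor. We show that every module in $\OO$ has a canonical deformation to a module over the quantum supergroup, on which the monodromy around $\ker\alpha$ is $u_\alpha^{-1}$ (Theorem~\ref{thm:main}). These loops generate the fundamental group, so the whole monodromy representation is determined.

Our main tool is the dynamical KZ equation. Toledano Laredo \cite{T2} used it to construct a twist which trivializes the KZ associator, and Toledano Laredo and Xu \cite{TX} showed that its Stokes matrix is the $R$-matrix. The case of $\mathfrak{gl}(m|n)$ is studied in \cite{LWX}, and the semiclassical picture is due to Boalch \cite{Bo}. We need these constructions for a larger class of algebras, so we derive them again. As in \cite{SYC}, we treat the equation as a scattering problem and deform paths into regions where all but one of the interactions are negligible. Factorization by slopes goes back to Reineke \cite{Re}, and was related to Stokes factors in \cite{BT}. Operators built from the subalgebras attached to walls also occur in the quantum difference equations of Okounkov and Smirnov \cite{OS}.

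The proof has three steps. We first treat the subalgebra $\g_{[\alpha]}$ spanned by $\h$ and the root spaces along one line. We do not assume that it is contragredient, and we recover the local monodromy from its scattering matrix by a linear equation. Next we cross the walls one after another, which factors the scattering matrix of $\g$ into those of the $\g_{[\alpha]}$. Finally, the components of this matrix at the simple roots yield the generators of the quantum supergroup, and the matrix itself turns out to be $\Theta$. No deformation cohomology and no Serre relations are needed.

As in \cite{AT1, AT2}, the parameter of the connection is formal. For Verma and simple modules we deduce the result for all complex values outside a discrete set. We do not treat the exceptional values, nor the extension of the monodromy by a Weyl group on integrable modules.

Section~\ref{sec:scatt} contains the analysis and makes no use of quantum groups. These enter in Section~\ref{sec:quantum}, where the main theorem is proved. Our references for contragredient Lie algebras and superalgebras are \cite{Ka, Mu}.

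\section{Scattering for the dynamical KZ connection}\label{sec:scatt}

\subsection{The setup}

Let $\h$ be a finite-dimensional complex vector space with a nondegenerate symmetric bilinear form, and let $h_\gamma\in\h$ correspond to $\gamma\in\h^*$. Fix linearly independent $\alpha_1,\dots,\alpha_r\in\h^*$ with parities $|\alpha_i|\in\Z/2\Z$. No condition is imposed on the numbers $(\alpha_i,\alpha_j)$. Consider the Lie superalgebra generated by $\h$ and elements $e_i,f_i$ of weights $\pm\alpha_i$ and parity $|\alpha_i|$, subject to $[\h,\h]=0$ and $[e_i,f_j]=\delta_{ij}h_{\alpha_i}$. Let $\g=\n_-\oplus\h\oplus\n_+$ be its quotient by the largest ideal meeting $\h$ trivially. The form extends to a nondegenerate even supersymmetric invariant form on $\g$ with $(e_i,f_i)=1$. The Koszul sign rule is in force throughout.

Let $\Phi\supset\Phi^+$ be the sets of roots and of positive roots. Put $Q=\sum\Z\alpha_i$ and $Q_+=\sum\Z_{\ge0}\alpha_i$, and let $P$ be the set of indivisible elements of $Q_+\setminus\{0\}$. We call $\mu\in\h$ \emph{dominant} if all $\alpha_i(\mu)$ are real and positive. For $\alpha\in\Phi^+$ choose bases $e_\alpha^k$ of $\g_\alpha$ and $f_\alpha^k$ of $\g_{-\alpha}$ with $(e_\alpha^k,f_\alpha^l)=\delta_{kl}$, and set
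\[
K_\alpha=\sum_kf_\alpha^ke_\alpha^k,\qquad
\Omega_\alpha=(-1)^{|\alpha|}\sum_ke_\alpha^k\otimes f_\alpha^k,\qquad
\Omega_{-\alpha}=\sum_kf_\alpha^k\otimes e_\alpha^k .
\]
Let $\Omega_0\in\h\otimes\h$ be dual to the form, and let $C_0$ be its image in $S^2\h$. For a subspace $\Pi\subseteq\R Q$ set
\[
\g_\Pi=\h\oplus\bigoplus_{\alpha\in\Phi\cap\Pi}\g_\alpha,\qquad
K_\Pi=\sum_{\alpha\in\Phi^+\cap\Pi}K_\alpha,\qquad
\Omega_\Pi=\Omega_0+\sum_{\alpha\in\Phi\cap\Pi}\Omega_\alpha ,
\]
and $C_\Pi=K_\Pi+\frac12C_0$. We write $[\alpha]=\R\alpha$.

These sums lie in the following completion. The subspace of total weight $\gamma$ in $U(\g)^{\otimes n}$ is
\[
\bigoplus_{\beta\in Q_+}U(\n_-^{\oplus n})_{\gamma-\beta}\otimes S(\h^{\oplus n})\otimes U(\n_+^{\oplus n})_\beta .
\]
Replacing this direct sum by the product, and then summing over $\gamma$, we obtain an algebra $\widehat U_n$. The standard coproduct $\Delta$ extends to these algebras. Let $A_n\subset\widehat U_n$ be the subalgebra of weight zero. It is the inverse limit of its quotients by the ideals $I_N$ formed by the terms with $\hgt\beta>N$. Only finitely many $K_\alpha$ and $\Omega_\alpha$ are nonzero modulo $I_N$. For $Z\in A_2$ we denote by $Z^\gamma$ the component whose tensor factors have weights $\gamma$ and $-\gamma$.

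Let $\OO$ be the category of weight modules with finite-dimensional weight spaces whose weights lie in a finite union of sets $\la-Q_+$. The algebra $\widehat U_n$ acts on $n$-fold tensor products of such modules, and each weight space is killed by some $I_N$. Choose $\rho$ with $2(\rho,\alpha_i)=(\alpha_i,\alpha_i)$. We call $\la$ \emph{generic} if $2(\la+\rho,\beta)\ne(\beta,\beta)$ for all nonzero $\beta\in Q_+$. The Casimir operator shows that the Verma module $M(\la)$ is then simple.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[$($a$)$]
\item An element of $\widehat U_n$ which kills $M(\la_1)\otimes\dots\otimes M(\la_n)$ for all generic $\la_1,\dots,\la_n$ is zero.
\item A primitive element of $\widehat U_1$ of weight $\gamma$ lies in $\g_\gamma$, where $\g_0=\h$.
\item The elements $C_\Pi\otimes1+1\otimes C_\Pi$ and $D_\Pi:=K_\Pi\otimes1+1\otimes K_\Pi-\Omega_0$ commute with every $\Omega_\gamma$, $\gamma\in\Pi$. Moreover, $[K_\Pi,K_\alpha]=0$ for $\alpha\in\Phi^+\cap\Pi$.
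\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that the element is nonzero. Among the multidegrees $(\beta_1,\dots,\beta_n)$ occurring in its $U(\n_+^{\oplus n})$-factors, choose a minimal one. Write the corresponding component as $\sum y_kp_{kl}x_l$, using bases $y_k$ of $U(\n_-^{\oplus n})$ and $x_l$ of $U(\n_+^{\oplus n})$. Only this component acts on $\bigotimes_jM(\la_j)_{\la_j-\beta_j}$. By simplicity the $x_l$ define independent linear forms on that space. So all the polynomials $p_{kl}$ vanish on a Zariski dense set, a contradiction.

(b) The isomorphism $U(\g)\cong U(\n_-)\otimes S(\h)\otimes U(\n_+)$ respects coproducts. Hence each component of a primitive element is primitive in $U(\g)$, and lies in $\g$.

(c) We have
\begin{equation}\label{eq:DC}
\Delta(C_\Pi)=C_\Pi\otimes1+1\otimes C_\Pi+\Omega_\Pi .
\end{equation}
The form on $\g_\Pi$ is invariant and nondegenerate, so $\Omega_\Pi$ commutes with $\Delta(\g_\Pi)$ and hence with $\Delta(C_\Pi)$. Thus $C_\Pi\otimes1+1\otimes C_\Pi$ commutes with $\Omega_\Pi$, and therefore with its components $\Omega_\gamma$. It differs from $D_\Pi$ by $\frac12\Delta(C_0)$, which is central in $A_2$. The last claim follows by multiplying the two tensor factors in the relation for $\gamma=-\alpha$.
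\end{proof}

\subsection{The connections}

Let $\hbar$ be a formal variable. We write $\ii=\sqrt{-1}$ and $q^x=e^{\pi\ii\hbar x}$. The \emph{Casimir connection} is
\[
\nabla=d-\hbar\sum_{\alpha\in\Phi^+}K_\alpha\dlog\alpha .
\]
Modulo $I_N$ it is regular on
\[
X_N=\{\mu\in\h\mid\alpha(\mu)\ne0\text{ for all }\alpha\in P\text{ with }\hgt\alpha\le N\}.
\]
By Kohno's criterion (see \cite{T1}), it is flat if $[K_{[\alpha]},K_\Pi]=0$ for every plane $\Pi$ containing $\alpha$. This holds by Lemma~\ref{lem:basic}(c).

Put $\eta(x)=e^{-\ii x}dx/x$ and $z_{ab}=z_a-z_b$. Consider the $A_n$-valued form in the variables $z_1,\dots,z_n,\mu$ given by
\begin{equation}\label{eq:omega}
\omega_n=\sum_{a<b}\Big(\Omega_0^{ab}\dlog z_{ab}+\sum_{\alpha\in\Phi}\Omega_\alpha^{ab}\,\eta\big(z_{ab}\alpha(\mu)\big)\Big)
+\sum_a\sum_{\alpha\in\Phi^+}K_\alpha^{(a)}\dlog\alpha(\mu).
\end{equation}
The connection $d-\hbar\omega_n$ is a gauge transform of the joint system of \cite{FMTV}. To see that it is flat, note first that $\omega_n$ is closed. It is obtained by applying $\Ad\exp(-\ii\sum_az_a\mu^{(a)})$ pointwise to
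\[
\sum_{a<b}\Omega_{\R Q}^{ab}\dlog z_{ab}+\sum_{\alpha\in\Phi^+}\Delta^{(n)}(K_\alpha)\dlog\alpha(\mu).
\]
These two sums are the KZ form and the Casimir form. Each has square zero, and the coefficients of one commute with those of the other. Hence $\omega_n\wedge\omega_n=0$. The same argument applies if $\Phi$ is replaced by $\Phi\cap\Pi$.

Parallel transport takes values in $A_n[[\hbar]]$, with later parts of a path written on the left. Modulo $I_N$, each of its coefficients is a finite sum of iterated integrals with values in a fixed finite-dimensional space. All limits and estimates refer to these coefficients, with constants depending on $N$ and on the power of $\hbar$. For functions of a real parameter $L\to\infty$, we write $F\approx F'$ if every such coefficient of $F-F'$ is $O(L^{-c})$ for some $c>0$. This relation is preserved under multiplication by elements whose coefficients grow at most like powers of $\log L$.

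\begin{lemma}\label{lem:avg}
Consider a connection $d-\hbar\sum_kx_k\phi_k$, with $x_k\in A_n$ and scalar forms $\phi_k$, along a path depending on $L$. Assume that $\int|\phi_k|=O(\log L)$ for all $k$. If the integrals of $\phi_1$ over all initial segments are uniformly $O(L^{-c})$, then deleting $x_1\phi_1$ does not change the transport up to $\approx$.
\end{lemma}

\begin{proof}
Let $T(s,s')$ and $T'(s,s')$ be the transports from time $s'$ to time $s$, before and after the deletion. Then
\[
T(1,0)-T'(1,0)=\hbar\int_0^1T(1,s)\,x_1\,T'(s,0)\,\phi_1(s).
\]
The coefficients of $T(1,s)$ and $T'(s,0)$, and their total variations in $s$, are bounded by powers of $\log L$. Now integrate by parts.
\end{proof}

We shall delete terms of two kinds. A term is \emph{small} if $\int|\phi|=O(L^{-c})$. It is \emph{oscillating} if $\phi=e^{-\ii ax}dx/(x+\ii y)$, where $a\ne0$ is a fixed real number, $y$ is real, and $x$ runs over a real interval on which $|x+\ii y|^{-1}=O(L^{-c})$. In the second case one integration by parts gives the hypothesis on $\phi_1$.

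\subsection{The scattering matrix}

Fix $\Pi$ and a dominant $\mu$. In this subsection only roots in $\Pi$ are used, and $\Omega=\Omega_\Pi$. Let $T(z\to z')$ be the transport of $d-\hbar\omega_2$ in the variable $z=z_{12}$, along a path in the closed upper half-plane which avoids $0$. Lemma~\ref{lem:avg} gives
\[
T(L\to L')\approx(L'/L)^{\hbar\Omega_0},\qquad T(1/L\to1/L')\approx(L/L')^{\hbar\Omega},
\]
uniformly for $L\le L'\le2L$. Summing the errors over dyadic intervals, we find an element $J\in1+\hbar A_2[[\hbar]]$ with
\begin{equation}\label{eq:J}
T(L\to1/L)\approx L^{-\hbar\Omega}\,J\,L^{-\hbar\Omega_0}.
\end{equation}
We have $T(1/L\to-1/L)\approx q^\Omega$, and the substitution $z\mapsto-z$ exchanges the two tensor factors. Therefore
\begin{equation}\label{eq:R}
T(L\to-L)\approx L^{\hbar\Omega_0}\,R\,L^{-\hbar\Omega_0},\qquad\text{where }R=J_{21}^{-1}q^\Omega J .
\end{equation}
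We call $R=R_\Pi(\mu)$ the \emph{scattering matrix}, and we put $\Delta_J=J^{-1}\Delta(\cdot)J$. For semisimple Lie algebras the next proposition is contained in \cite{T2, TX}.

\begin{proposition}\label{prop:R}
\begin{enumerate}[$($a$)$]
\item We have $R=q^{\Omega_0}+\sum_{\gamma(\mu)>0}R^\gamma$, and
\[
q^{-\Omega_0}R\equiv1+2\pi\ii\hbar\sum_{\alpha\in\Phi^+\cap\Pi}\Omega_\alpha\pmod{\hbar^2}.
\]
\item $R\Delta_J(x)=\Delta_J^{\rm op}(x)R$ for all $x$ in the completion of $U(\g_\Pi)$.
\item $(\Delta_J\otimes1)R=R_{13}R_{23}$ and $(1\otimes\Delta_J)R=R_{13}R_{12}$.
\end{enumerate}
In particular, $R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}$.
\end{proposition}

\begin{proof}
(a) The first order term is a residue computation. Next, move the path in \eqref{eq:R} to the line $z=x+\ii y$, with $y>0$ fixed. On the two vertical segments all terms are small. On the line we have
\[
\eta(z\alpha(\mu))=e^{y\alpha(\mu)}\,e^{-\ii\alpha(\mu)x}\,\frac{dx}{x+\ii y}.
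\]
Hence $R^\gamma=e^{y\gamma(\mu)}R_y^\gamma$, where $R_y$ is the normalized transport along the line with the factors $e^{y\alpha(\mu)}$ omitted. Now let $y\to\infty$, and cut the line at $x=\pm y,\pm2y,\pm4y,\dots$. On each piece all terms except $\Omega_0\dlog z$ are oscillating. Lemma~\ref{lem:avg} gives errors $O((2^ky)^{-c})$ on the $k$-th pieces, so $R_y\to q^{\Omega_0}$. Thus $R^0=q^{\Omega_0}$, and $R^\gamma=0$ if $\gamma\ne0$ and $\gamma(\mu)\le0$.

(b) This follows from \eqref{eq:R} and the invariance of $\Omega$.

(c) Put $a=\hbar\Omega_0^{13}$, $b=\hbar\Omega_0^{23}$ and $c=\hbar\Omega_0^{12}$. Fix $z_2=0$. We move $z_1$ from $L$ to $1/L$, and $z_3$ from $-L^2$ to $L^2$ passing below $z_1$ and $z_2$. By flatness, the two possible orders of these moves give the same transport.

When $z_1$ moves with $z_3=\pm L^2$, the terms involving $z_{13}$ are small. In both cases the transport is $\approx L^{-\hbar\Omega^{12}}J_{12}L^{-c}$.

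When $z_3$ moves with $z_1=1/L$, let it follow the real axis except for the lower unit semicircle. Replacing $z_{13}$ by $z_{23}$ changes $\omega_3$ by small terms. So the transport is $\approx L^{2a+2b}(\Delta\otimes1)(R)L^{-2a-2b}$.

When $z_3$ moves with $z_1=L$, use unit semicircles below $0$ and $L$, and cut the path at $\pm\sqrt L$ and $L\pm\sqrt L$. On the second piece the terms involving $z_{13}$ are small, and on the fourth so are those involving $z_{23}$. On the other three pieces all $\eta$-terms are oscillating. The five transports, in the order in which they occur, are
\[
\approx\ L^{-a-3b/2},\quad L^{b/2}R_{23}L^{-b/2},\quad L^{(b-a)/2},\quad L^{a/2}R_{13}L^{-a/2},\quad L^{3a/2+b}.
\]
Since $R_{13}$ commutes with $b+c$ and $R_{23}$ with $a+c$, their composite is
\[
L^{2a+b}R_{13}L^{b-a}R_{23}L^{-a-2b}=L^{2a+2b+c}R_{13}R_{23}L^{-2a-2b-c}.
\]

Now $a+b$ commutes with $J_{12}$ and $\Omega^{12}$, and $\Omega^{12}$ commutes with $(\Delta\otimes1)(R)$. Comparing the two orders and cancelling the powers of $L$, we get $(\Delta\otimes1)(R)J_{12}=J_{12}R_{13}R_{23}$. This is the first identity. For the second, fix $z_3=0$, move $z_2$ from $L$ to $1/L$ and $z_1$ from $L^2$ to $-L^2$ above the other points, and repeat the argument. The Yang--Baxter equation follows from (b) and (c).
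\end{proof}

\subsection{The subalgebra of a wall}

Let $Z=\sum_ia_i\otimes b_i\in A_2[[\hbar]]$ satisfy $Z^\gamma=0$ for $\gamma\notin Q_+$. For $x\in A_1[[\hbar]]$ define the contraction
\[
Z\langle x\rangle=\sum_i(-1)^{|a_i||b_i|}\,b_i\,x\,a_i .
\]
The sum converges in $A_1[[\hbar]]$, since the $a_i$ do not lower weights. On a weight space of a module in $\OO$ it is a finite sum of partial traces. If $Z^0=1$, let $u(Z)$ be the unique solution of
\begin{equation}\label{eq:u}
\sum_{\gamma\in Q_+}Z^\gamma\big\langle q^{-h_\gamma}u(Z)\big\rangle=1 .
\end{equation}
Explicitly, $u(Z)=\sum_{m\ge0}(-\tau)^m(1)$, where $\tau(x)=\sum_{\gamma\ne0}Z^\gamma\langle q^{-h_\gamma}x\rangle$.

For $\alpha\in P$ put $R_\alpha=R_{[\alpha]}(\mu)$, where $\mu$ is any dominant element with $\alpha(\mu)=1$. By Proposition~\ref{prop:R}(a), its components have degrees in $\Z_{\ge0}\alpha$. The next proof follows Drinfeld's computation of the coproduct of his element \cite{Dr}, but avoids the antipode.

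\begin{proposition}\label{prop:wall}
We have $u(q^{-\Omega_0}R_\alpha)=q^{-2K_{[\alpha]}}$.
\end{proposition}

\begin{proof}
Take $\Pi=[\alpha]$, and write $R=R_\alpha=\sum_ia_i\otimes b_i$ and $v=q^{2C_\Pi}$. The map $x\mapsto R\langle x\rangle$ is the identity modulo $\hbar$, so there is a unique $w$ with $R\langle w\rangle=1$. Evaluating on a vector of weight $\nu$ and using $(\nu+\gamma,\nu)-(\nu+\gamma,\nu+\gamma)=-(\nu+\gamma,\gamma)$, we get
\[
R\langle q^{-C_0}x\rangle=\sum_\gamma(q^{-\Omega_0}R)^\gamma\langle q^{-h_\gamma}x\rangle .
\]
Hence $w=q^{-C_0}u(q^{-\Omega_0}R)$, and we must show that $vw=1$.

By Lemma~\ref{lem:basic}(c), $v\otimes v$ commutes with $\Omega$ and $J$. So \eqref{eq:DC} gives
\begin{equation}\label{eq:Dv}
\Delta_J(v)=(v\otimes v)J^{-1}q^{2\Omega}J=(v\otimes v)R_{21}R .
\end{equation}
By Proposition~\ref{prop:R}(c), $(\Delta_J\otimes\Delta_J)R=R_{14}R_{13}R_{24}R_{23}$. Suppressing Koszul signs, we obtain
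\begin{align*}
\sum\Delta_J(b_i)(w\otimes w)\Delta_J(a_i)
&=\sum b_jb_l\,w\,a_ia_j\otimes b_ib_k\,w\,a_ka_l\\
&=\sum b_jb_l\,w\,a_ia_j\otimes b_ia_l\\
&=\sum b_lb_j\,w\,a_ja_i\otimes a_lb_i\\
&=\sum b_la_i\otimes a_lb_i=R_{21}R .
\end{align*}
The second and fourth equalities use $R\langle w\rangle=1$. The third is the image of the Yang--Baxter equation under $x\otimes y\otimes z\mapsto zwx\otimes y$. All these contractions are finite sums of partial traces on tensor products of Verma modules, where it suffices to work by Lemma~\ref{lem:basic}(a).

Since $R_{21}R=J^{-1}q^{2\Omega}J$ commutes with every $\Delta_J(b_i)$, the element $(R_{21}R)^{-1}(w\otimes w)$ solves the equation $\sum\Delta_J(b_i)\,y\,\Delta_J(a_i)=1$. So does $\Delta_J(w)$, and the solution is unique. Together with \eqref{eq:Dv} this gives $\Delta_J(vw)=vw\otimes vw$.

Suppose that $vw=1+\hbar^kx+\cdots$ with $x\ne0$. Then $x$ is primitive of weight zero, so $x\in\h$ by Lemma~\ref{lem:basic}(b). On a highest weight vector of weight $\la$, the elements $v$ and $w$ act by $q^{(\la,\la)}$ and $q^{-(\la,\la)}$. Hence $\la(x)=0$ for every $\la$, a contradiction.
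\end{proof}

\subsection{A sequence of wall-crossings}\label{sec:line}

From now on we fix a dominant base point $\mu$. The symbols $J$, $R$, $\Omega$ and $K$ refer to $\Pi=\R Q$, and we put $S=q^{-\Omega_0}R$. Choose a dominant $\xi$ for which the \emph{slopes}
\[
s(\alpha)=\alpha(\mu)/\alpha(\xi),\qquad\alpha\in P,
\]
are pairwise distinct. This excludes only countably many hyperplanes. All products over $P$ are ordered so that the slope decreases from left to right.

The line $\mu_t=\mu+t\xi$, $t\in\C$, meets $\ker\alpha$ at $t_\alpha=-s(\alpha)$. Let $\ell_\alpha$ be the loop which goes from $t=0$ through the upper half-plane towards $t_\alpha$, circles this point once counterclockwise, and returns. The line meets the hyperplanes removed in $X_N$ transversally and at distinct points. By the Zariski--Lefschetz theorem \cite{Di}, its intersection with $X_N$ carries all of $\pi_1(X_N,\mu)$. So this group is generated by the $\ell_\alpha$ with $\hgt\alpha\le N$.

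Let $Y(t)$ be the transport of $\nabla$ from $\mu$ to $\mu_t$ through the upper half-plane. Near the regular singular point $t_\alpha$ we have
\begin{equation}\label{eq:G}
Y(t)=\big(1+O(t-t_\alpha)\big)\,\alpha(\mu_t)^{\hbar K_{[\alpha]}}\,G_\alpha,\qquad0\le\arg\alpha(\mu_t)\le\pi,
\end{equation}
for a unique $G_\alpha\in1+\hbar A_1[[\hbar]]$. Set
\[
S_\alpha=(G_\alpha\otimes G_\alpha)^{-1}\,q^{-\Omega_0}R_\alpha\,(G_\alpha\otimes G_\alpha)=1+\sum_{k\ge1}S_\alpha^{k\alpha}.
\]

\begin{proposition}\label{prop:seq}
\begin{enumerate}[$($a$)$]
\item The monodromy of $\nabla$ along $\ell_\alpha$ is $u(S_\alpha)^{-1}$.
\item We have $S=\prod_{\alpha\in P}S_\alpha$. In particular, $S^\gamma=0$ unless $\gamma\in Q_+$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By \eqref{eq:G} the monodromy is $G_\alpha^{-1}q^{2K_{[\alpha]}}G_\alpha$. Since $G_\alpha$ commutes with $\h$, equation \eqref{eq:u} is compatible with conjugation by $G_\alpha$. Now apply Proposition~\ref{prop:wall}.

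(b) We work modulo $I_N$. Fix $z_{12}=L$, and let $t$ run from $0$ along the negative real axis, passing above each $t_\alpha$ on a semicircle of radius $1/L$. Cut this path at the points $t_\alpha^\pm=t_\alpha\pm L^{-1/2}$. On the pieces away from the $t_\alpha$, all $\eta$-terms of $\omega_2$ are oscillating. There the transport is, up to $\approx$, the tensor square of the transport of $\nabla$.

On the piece from $t_\alpha^+$ to $t_\alpha^-$ all exponentials in \eqref{eq:omega} are bounded, so the terms of the roots outside $[\alpha]$ are small. In the variable $x=L\alpha(\mu_t)$ the remaining terms are
\[
\Big(\Omega_0\dlog x+\sum_{k\ne0}\Omega_{k\alpha}\,\eta(kx)\Big)+D_{[\alpha]}\dlog x .
\]
The bracket is the form which defines $R_\alpha$, and $D_{[\alpha]}$ commutes with its coefficients. Put $\epsilon=\alpha(\xi)L^{-1/2}$ and $\kappa=K_{[\alpha]}\otimes1+1\otimes K_{[\alpha]}$, so that $D_{[\alpha]}=\kappa-\Omega_0$. By \eqref{eq:R}, the transport along this piece is
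\begin{align*}
&\approx q^{D_{[\alpha]}}(L\epsilon)^{\hbar\Omega_0}R_\alpha(L\epsilon)^{-\hbar\Omega_0}
=L^{\hbar\Omega_0}\,q^\kappa\epsilon^{\hbar\kappa}\,(q^{-\Omega_0}R_\alpha)\,\epsilon^{-\hbar\kappa}\,L^{-\hbar\Omega_0}\\
&\approx L^{\hbar\Omega_0}\,Y(t_\alpha^-)^{\otimes2}\,S_\alpha\,\big(Y(t_\alpha^+)^{\otimes2}\big)^{-1}L^{-\hbar\Omega_0},
\end{align*}
where the last step is \eqref{eq:G}. Note that $\Omega_0$ commutes with $Y(t)^{\otimes2}$. Multiplying the pieces, we see that the transport from $0$ to a regular point $t<0$ is
\begin{equation}\label{eq:cross}
\approx L^{\hbar\Omega_0}\,Y(t)^{\otimes2}\prod_{s(\alpha)<-t}S_\alpha\;L^{-\hbar\Omega_0}.
\end{equation}

Choose $t$ so negative that $-\mu_t$ is dominant. We compute the same transport along a second path: first the arc $e^{\ii\theta}\mu$, $0\le\theta\le\pi$, and then the segment from $-\mu$ to $\mu_t$. Both paths lie in the subset of $X_N$ on which all $\operatorname{Im}\alpha_i\ge0$. This subset is star-shaped about $\ii\xi$, so the paths are homotopic.

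On the line $\{\zeta\mu\}$, the form $\omega_2$ is the form defining $R$, taken in the variable $z=L\zeta$, plus the commuting term $D_{\R Q}\dlog\zeta$. So the transport along the arc is
\[
q^{D_{\R Q}}\,T(L\to-L)\approx L^{\hbar\Omega_0}(q^K\otimes q^K)\,S\,L^{-\hbar\Omega_0}.
\]
Here $q^K$ is the transport of $\nabla$ along the arc. On the segment all $\eta$-terms are oscillating. The total transport is therefore $\approx L^{\hbar\Omega_0}Y(t)^{\otimes2}SL^{-\hbar\Omega_0}$. Comparison with \eqref{eq:cross} proves (b).
\end{proof}

\section{Monodromy via quantum supergroups}\label{sec:quantum}

We now express the elements $S_\alpha$ in algebraic terms.

\subsection{Preliminaries}

Put $\KK=\C((\hbar))$, $U^0=S(\h)[[\hbar]]$ and $h_i=h_{\alpha_i}$. Let $\widetilde U_q$ be the $\C[[\hbar]]$-superalgebra generated by $U^0$ and elements $E_i,F_i$ of weights $\pm\alpha_i$ and parity $|\alpha_i|$, subject to
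\begin{equation}\label{eq:EF}
[E_i,F_j]=\delta_{ij}\frac{q^{h_i}-q^{-h_i}}{q-q^{-1}} .
\end{equation}
It has a (topological) coproduct $\Delta_q$ for which $\h$ is primitive and
\begin{equation}\label{eq:cop}
\Delta_qE_i=E_i\otimes q^{h_i}+1\otimes E_i,\qquad\Delta_qF_i=F_i\otimes1+q^{-h_i}\otimes F_i .
\end{equation}
The \emph{quantum supergroup} $U_q$ is the quotient of $\widetilde U_q$ by the radicals of the standard pairing between the free algebras on the $E_i$ and on the $F_i$. We use three standard facts. See \cite[Chapters~3, 4 and~6]{Lu}, and \cite{Ya, AY} for superalgebras and general diagonal braidings.
\begin{enumerate}[$($I$)$]
\item $U_q\cong U^-\otimes U^0\otimes U^+$, and the weight spaces $U^\pm_{\pm\beta}$ are free $\C[[\hbar]]$-modules of the same finite rank.
\item For generic $\la$ the Verma module over $U_q$ becomes simple over $\KK$, by the quantum Casimir operator.
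\item There is a quasi-$R$-matrix $\Theta=\sum_{\beta\in Q_+}\Theta^\beta$, with $\Theta^0=1$ and $\Theta^\beta\in\KK\otimes U^+_\beta\otimes U^-_{-\beta}$, such that for all $j$
\begin{equation}\label{eq:Theta}
\Theta\,(F_j\otimes1+q^{-h_j}\otimes F_j)=(F_j\otimes1+q^{h_j}\otimes F_j)\,\Theta .
\end{equation}
\end{enumerate}

There is a unique \emph{slope factorization}
\begin{equation}\label{eq:slope}
\Theta=\prod_{\alpha\in P}\Theta_\alpha,\qquad\Theta_\alpha=1+\sum_{k\ge1}\Theta_\alpha^{k\alpha},\qquad\Theta_\alpha^{k\alpha}\in\KK\otimes U^+_{k\alpha}\otimes U^-_{-k\alpha}.
\end{equation}
Indeed, the component of degree $k\alpha$ of the product is $\Theta_\alpha^{k\alpha}$ plus products of terms of smaller height, so the factors are found recursively. Put $u_\alpha=u(\Theta_\alpha)$, as defined by \eqref{eq:u}. After extension of scalars to $\KK$, it acts on every weight module over $U_q$ whose weights are bounded above.

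\subsection{The quantum supergroup from the scattering matrix}

\begin{proposition}\label{prop:psi}
There is a homomorphism $\Psi:U_q\to\widehat U_1[[\hbar]]$, depending only on $\mu$, with the following properties.
\begin{enumerate}[$($a$)$]
\item It is the identity on $U^0$, and it intertwines $\Delta_q$ with $\Delta_J$.
\item It induces an isomorphism $U_q/\hbar U_q\to U(\g)$ with $E_i\mapsto e_i$ and $F_i\mapsto f_i$.
\item $(\Psi\otimes\Psi)(\Theta)=S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $S$ has components only in $Q_+$, Proposition~\ref{prop:R}(c) gives
\begin{align}
(\Delta_J\otimes1)S^{\alpha_i}&=S^{\alpha_i}_{13}\,(1\otimes q^{h_i}\otimes1)+S^{\alpha_i}_{23},\label{eq:hex1}\\
(1\otimes\Delta_J)S^{\alpha_i}&=S^{\alpha_i}_{12}+S^{\alpha_i}_{13}\,(1\otimes q^{-h_i}\otimes1).\label{eq:hex2}
\end{align}
Expand the second factor of $S^{\alpha_i}$ in a PBW basis. By \eqref{eq:hex1}, each coefficient $x$ has weight $\alpha_i$ and satisfies
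\begin{equation}\label{eq:skew}
\Delta_J(x)=x\otimes q^{h_i}+1\otimes x .
\end{equation}
Write the coefficient of $f_i$ as $(-1)^{|\alpha_i|}(q-q^{-1})\mathsf E_i$. Then $\mathsf E_i\equiv e_i$ modulo $\hbar$, by Proposition~\ref{prop:R}(a). The lowest order term of any solution of \eqref{eq:skew} of weight $\alpha_i$ is primitive, so it is a multiple of $e_i$ by Lemma~\ref{lem:basic}(b). By successive subtraction, every such solution lies in $\C[[\hbar]]\mathsf E_i$. Hence
\[
S^{\alpha_i}=(-1)^{|\alpha_i|}(q-q^{-1})\,\mathsf E_i\otimes\mathsf F_i
\]
for a unique $\mathsf F_i$, and $\mathsf F_i\equiv f_i$ modulo $\hbar$. By \eqref{eq:hex2}, $\Delta_J\mathsf F_i=\mathsf F_i\otimes1+q^{-h_i}\otimes\mathsf F_i$.

Proposition~\ref{prop:R}(b) for $x=\mathsf F_j$ now reads
\begin{equation}\label{eq:SF}
S\,(\mathsf F_j\otimes1+q^{-h_j}\otimes\mathsf F_j)=(\mathsf F_j\otimes1+q^{h_j}\otimes\mathsf F_j)\,S .
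\end{equation}
Its component with second factor of weight $-\alpha_i$ is the relation \eqref{eq:EF} for $\mathsf E_i$ and $\mathsf F_j$. We thus obtain a homomorphism $\widetilde U_q\to\widehat U_1[[\hbar]]$ satisfying (a).

For $V\in\OO$, this makes $V^q:=\bigoplus_\nu V_\nu[[\hbar]]$ a $\widetilde U_q$-module. If $V$ is a highest weight module, then so is $V^q$, by Nakayama's lemma. If moreover $V$ is simple, then $\KK\otimes V^q$ is simple, because the lowest order term of a singular vector is singular. By (I), every simple highest weight module over $\KK\otimes\widetilde U_q$ is a module over $U_q$. So the kernel of $\widetilde U_q\to U_q$ kills $M(\la)^q$ for all generic $\la$. By Lemma~\ref{lem:basic}(a), our homomorphism descends to a map $\Psi$ on $U_q$.

By (II), $\KK\otimes M(\la)^q$ is a quantum Verma module for generic $\la$. So the rank of $U^\pm_{\pm\beta}$ equals $\dim U(\n_\pm)_{\pm\beta}$. The surjections $U^\pm/\hbar U^\pm\to U(\n_\pm)$ are therefore bijective, which proves (b).

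Suppose that $Z=S-(\Psi\otimes\Psi)(\Theta)$ is nonzero, and let $\beta$ be minimal with $Z^\beta\ne0$. Then $\beta\ne0$, and \eqref{eq:Theta} and \eqref{eq:SF} show that $Z^\beta$ commutes with all $\mathsf F_j\otimes1$. It kills $v_\la\otimes M(\la')^q$, where $v_\la$ is the highest weight vector of $M(\la)^q$. Hence it kills $M(\la)^q\otimes M(\la')^q$ for all $\la$ and $\la'$. This contradicts Lemma~\ref{lem:basic}(a), and (c) follows.
\end{proof}

The exact functor $V\mapsto V^q$ is thus a deformation of $\OO$ to $U_q$-modules. By the proof above, $M(\la)^q$ is the quantum Verma module for every $\la$. Likewise, if $L(\la)$ is the simple quotient of $M(\la)$, then $\KK\otimes L(\la)^q$ is the simple module of highest weight $\la$.

\subsection{The monodromy theorem}

By Proposition~\ref{prop:psi}(c), the map $\Psi\otimes\Psi$ sends \eqref{eq:slope} to a slope factorization of $S$. Proposition~\ref{prop:seq}(b) provides another one. The recursion which determines the factors is the same in both cases, so
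\begin{equation}\label{eq:match}
(\Psi\otimes\Psi)(\Theta_\alpha)=S_\alpha\qquad\text{for all }\alpha\in P.
\end{equation}
Hence $u_\alpha$ acts on $V^q$ as $u(S_\alpha)$. Combining this with Proposition~\ref{prop:seq}(a), we arrive at our main theorem.

\begin{theorem}\label{thm:main}
Let $\g$ be a symmetrizable contragredient Lie superalgebra, and let $\mu$ and $\xi$ be as in Section~\ref{sec:line}. Let $V\in\OO$, and let $V_\nu$ be a weight space killed by $I_N$. Then the monodromy representation of the Casimir connection on $V_\nu[[\hbar]]=V^q_\nu$ is given on the generators of $\pi_1(X_N,\mu)$ by
\[
\ell_\alpha\longmapsto u_\alpha^{-1},\qquad\alpha\in P,\quad\hgt\alpha\le N .
\]
\end{theorem}

In particular, the algebraically defined operators $u_\alpha^{-1}$ satisfy the relations of $\pi_1(X_N,\mu)$. The theorem also has a numerical version.

\begin{corollary}\label{cor:num}
Let $V$ be $M(\la)$ or $L(\la)$. In a basis of $V^q_\nu$ consisting of vectors $F_{i_1}\cdots F_{i_k}v_\la$, the matrices of the $u_\alpha$ have entries in the field
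\[
\mathbb F=\mathbb Q\big(q,\ q^{(\alpha_i,\alpha_j)},\ q^{(\la,\alpha_i)}\big).
\]
For all complex $\hbar$ outside a discrete set, the monodromy representation of $\nabla$ on $V_\nu$ is equivalent to the specialization of $\ell_\alpha\mapsto u_\alpha^{-1}$.
\end{corollary}

\begin{proof}
The pairing, the element $\Theta$, the recursions \eqref{eq:slope} and \eqref{eq:u}, and the actions of $E_i$, $F_i$ and $q^{\pm h_i}$ are all defined over $\mathbb F$. This gives the first claim. Elements of $\mathbb F$ are meromorphic functions of $\hbar\in\C$, and the monodromy matrices are entire. So the condition for a matrix to intertwine the two representations is a finite linear system over the field of meromorphic functions on $\C$. By Theorem~\ref{thm:main}, the determinant is not identically zero on its solutions over the larger field $\KK$. Hence there is an invertible meromorphic solution. It remains to exclude the poles of the finitely many matrices involved and of their inverses.
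\end{proof}

\begin{example}
Let $r=2$ and $(\alpha_1,\alpha_2)\ne0$, with any parities, and let $s(\alpha_1)<s(\alpha_2)$. Put $a=q^{-2(\la,\alpha_1)}$, $b=q^{-2(\la,\alpha_2)}$ and $c=q^{(\alpha_1,\alpha_2)}$. The space $M(\la)^q_{\la-\alpha_1-\alpha_2}$ has the basis $F_1F_2v_\la$, $(-1)^{|\alpha_1||\alpha_2|}F_2F_1v_\la$. Solving \eqref{eq:Theta}, \eqref{eq:slope} and \eqref{eq:u} in this basis gives
\[
u_{\alpha_1}=\begin{pmatrix}ac^2&c(a-1)\\0&1\end{pmatrix},\qquad
u_{\alpha_2}=\begin{pmatrix}1&0\\c(b-1)&bc^2\end{pmatrix},
\]
\[
u_{\alpha_1+\alpha_2}=\begin{pmatrix}b&bc(1-a)\\c^{-1}(1-b)&1-b+ab\end{pmatrix}.
\]
The product $u_{\alpha_2}u_{\alpha_1+\alpha_2}u_{\alpha_1}$ is the scalar $abc^2$, which is the value of $q^{-2K}$, as it should be. For $\mathfrak{gl}(2|1)$ with two odd simple roots, the walls of $\alpha_1$ and $\alpha_2$ are isotropic. For $\widehat{\mathfrak{sl}}_2$, the wall of $\alpha_1+\alpha_2$ is imaginary.
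\end{example}

\subsection{Walls of rank one}

We say that $\alpha\in P$ has \emph{rank one} if $\dim\g_\alpha=1$ and $\g_{[\alpha]}$ is generated by $\h$ and $\g_{\pm\alpha}$. This holds for the real roots of a Kac--Moody algebra. It also holds for all indivisible positive roots when $\g$ is \emph{basic}, by which we mean that $\g$ is a finite-dimensional simple Lie algebra, $\mathfrak{gl}(m|n)$, $\mathfrak{osp}(m|2n)$, $D(2,1;a)$, $F(4)$ or $G(3)$.

\begin{corollary}\label{cor:rankone}
Let $\alpha$ have rank one. Then $\Theta_\alpha^\alpha=(-1)^{|\alpha|}(q-q^{-1})E_\alpha\otimes F_\alpha$, where $E_\alpha$ and $F_\alpha$ satisfy the relations of the quantum supergroup of $\g_{[\alpha]}$, and $\Theta_\alpha$ is the quasi-$R$-matrix of this subalgebra. If $\alpha$ is odd and isotropic, then the monodromy along $\ell_\alpha$ is
\[
1+(q-q^{-1})\,q^{h_\alpha}F_\alpha E_\alpha .
\]
\end{corollary}

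\begin{proof}
We have $[x,y]=(x,y)h_\beta$ for $x\in\g_\beta$ and $y\in\g_{-\beta}$. So every nonzero ideal of $\g_{[\alpha]}$ meets $\h$, and $\g_{[\alpha]}$ is contragredient with the single simple root $\alpha$. Apply Proposition~\ref{prop:psi} to $\g_{[\alpha]}$ and conjugate by $G_\alpha$. This proves the first assertion for $S_\alpha$. It transfers to $\Theta_\alpha$ by \eqref{eq:match}, since $\Psi$ is injective modulo $\hbar$.

In the odd isotropic case $E_\alpha^2=F_\alpha^2=0$, and \eqref{eq:u} gives $u_\alpha=1-(q-q^{-1})q^{-h_\alpha}F_\alpha E_\alpha$. By \eqref{eq:EF}, its inverse is the stated element.
\end{proof}

\begin{remark}
For basic $\g$, the element $\Theta$ is an ordered product of $q$-exponentials in the quantum root vectors \cite{KT1, Ya}. By the uniqueness in \eqref{eq:slope}, the elements $E_\alpha$ and $F_\alpha$ are, up to scalars, the root vectors for the convex order given by the slopes. The operator $u_\alpha^{-1}$ is the normally ordered quantum Casimir operator of the subalgebra which they generate. For a simple Lie algebra this is the description of the monodromy found in \cite{AT2}.
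\end{remark}

\subsection{Even and odd reflections}

Let $\g$ be basic. All sums over roots are then finite, and $\Psi$ is an isomorphism from the $\hbar$-adic completion of $U_q$ onto $U(\g)[[\hbar]]$. We keep the name $U_q$ for this completion.

Fix $j$, and choose $\xi$ so that $\alpha_j$ has the smallest slope. Let $\mu'=\mu_t$ be a real point of our line lying beyond $\ker\alpha_j$ and before any other root hyperplane, and put $Y=Y(t)$. The point $\mu'$ is dominant for the simple system obtained by the even or odd reflection in $\alpha_j$, and $\g$ is contragredient for this system too. Let $U_q'$, $\Delta_q'$, $J'$ and $\Psi'$ be the corresponding objects. Note that $\Theta_{\alpha_j}=\sum_k\Theta^{k\alpha_j}$ is the quasi-$R$-matrix in $E_j$ and $F_j$.

\begin{theorem}\label{thm:refl}
The isomorphism $T_j=\Psi^{-1}\circ\Ad(Y^{-1})\circ\Psi'$ from $U_q'$ to $U_q$ is the identity on $\h$ and satisfies
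\[
(T_j\otimes T_j)\,\Delta_q'(x)=\Theta_{\alpha_j}\,\Delta_q(T_jx)\,\Theta_{\alpha_j}^{-1},\qquad x\in U_q'.
\]
These two properties determine $T_j$ up to rescaling the generators of $U_q'$.
\end{theorem}

They are the twisting properties of the Lusztig isomorphisms for even and odd reflections, established in \cite{KT2}.

\begin{proof}
The first property holds because $Y$ has weight zero. For the second, move $z_{12}$ from $L$ to $1/L$ and move $\mu$ to $\mu'$, in both orders. At $z_{12}=1/L$, the form $\omega_2$ differs from $\sum\Delta(K_\alpha)\dlog\alpha$ by small terms, so its transport is $\approx\Delta(Y)$. At $z_{12}=L$ the transport is given by \eqref{eq:cross}, in which $S_{\alpha_j}$ is the only factor different from $1$. Using \eqref{eq:J} at $\mu$ and at $\mu'$, we get
\[
\Delta(Y)\,J=J'\,(Y\otimes Y)\,S_{\alpha_j}.
\]
It follows that $\Ad(Y^{-1})^{\otimes2}\Delta_{J'}(y)=S_{\alpha_j}\Delta_J(Y^{-1}yY)S_{\alpha_j}^{-1}$ for all $y\in U(\g)[[\hbar]]$. By Proposition~\ref{prop:psi}(a) and \eqref{eq:match}, this is the required formula.

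Two isomorphisms with these properties differ by a bialgebra automorphism of $U_q'$ which fixes $\h$. We saw that the solutions of \eqref{eq:skew} of a given simple weight are the multiples of the generator of that weight, and the same argument applies to the negative generators. So this automorphism rescales the generators.
\end{proof}

\end{document}
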